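\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\Spin}{\mathsf{Spin}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\g}{\mathrm g}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{\sc Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
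\newtheorem*{convention}{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Products of spheres with strongly positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct metrics with strongly positive curvature on $S^3\times S^3$, $S^5\times S^5$ and $S^7\times S^7$. This adds $S^5\times S^5$ to the list of closed manifolds with positive sectional curvature. It also shows that strongly positive curvature in even dimensions does not force a positive Euler characteristic, which answers a question of Bettiol and Mendes.
\end{abstract}

\maketitle

\section{Introduction}

A Riemannian manifold has \emph{strongly positive curvature} if its curvature operator becomes positive-definite after a suitable $4$-form is added to it. The condition goes back to Thorpe~\cite{thorpe} and was named by Grove, Verdiani and Ziller~\cite{gvz}. It implies positive sectional curvature ($\sec>0$), and it is implied by positivity of the curvature operator, which on closed manifolds occurs only for spherical space forms~\cite{bw}. Bettiol and Mendes~\cite{strongpos,flags} showed that, apart from the Cayley plane, every simply-connected homogeneous space with $\sec>0$ has a homogeneous metric with strongly positive curvature. They asked whether the condition has topological consequences beyond those known for $\sec>0$, and singled out one candidate: must a closed even-dimensional manifold with strongly positive curvature have $\chi>0$? See \cite[Sec.~6]{strongpos}.

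For $\sec>0$, the corresponding conjecture of Hopf has recently been disproved. After Brendle and Hung~\cite{bh} found a positively curved metric on $S^2\times S^2$, such metrics were constructed on $S^2\times S^3$ and $S^3\times S^3$ by Guo, Fang and Lu~\cite{gfl1,gfl2}, and on $S^7\times S^7$ by Li and Petersen~\cite{lp}. A positive answer to the question of Bettiol and Mendes would therefore separate the two curvature conditions topologically. We prove that the answer is negative, and obtain a new positively curved manifold along the way.

\begin{mainthm}\label{thm:A}
The manifolds $S^3\times S^3$, $S^5\times S^5$ and $S^7\times S^7$ admit Riemannian metrics with strongly positive curvature.
\end{mainthm}

We know of no earlier metric with $\sec>0$ on $S^5\times S^5$. For the other two products, Theorem~\ref{thm:A} strengthens the existence results of \cite{gfl2,lp}, on which our proof does not rely. Since all three manifolds have vanishing Euler characteristic, we obtain:

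\begin{mainthm}\label{thm:B}
In each of the dimensions $6$, $10$ and $14$, there is a closed simply-connected manifold with strongly positive curvature and $\chi=0$.
\end{mainthm}

Theorem~\ref{thm:A} follows from an algebraic criterion, valid for all $n\geq3$, for $S^n\times S^n$ to admit strongly positive curvature (Proposition~\ref{prop:criterion}). We verify it for $n=3,5,7$, which correspond to the rank one symmetric spaces
\begin{equation}\label{eq:pairs}
\SO(4)/\U(2)=S^2,\qquad \SO(6)/\U(3)=\C P^3,\qquad \SO(8)/\Spin(7)=\R P^7 .
\end{equation}
We make no claim about other values of $n$. Whether every closed manifold with $\sec>0$ admits strongly positive curvature remains open.

The proof starts from a Cheeger deformation \cite{cheeger,mueter} of the product metric along the diagonal action of $\SO(n+1)$. Its flat planes correspond to pairs of great circles that either coincide or span perpendicular planes. They are tangent to totally geodesic flat tori, so they cannot be made positively curved to first order~\cite{strake}. Instead, we perturb the metric so that the tori acquire a second fundamental form, and gain curvature at second order from the Gauss equation. This use of the Gauss equation appears in \cite{gfl1,fw}. The two families of tori, and a reduction to a single remaining torus, appear in~\cite{lp}.

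Where the gain vanishes, we use an idea of Fang and Wu~\cite{fw}: a slightly anisotropic metric on the group makes the great circles drift along each flat, and a correction term then redistributes the gain along the drift. For $n=5$, a positive-dimensional family of perpendicular tori must be treated in this way. We do so by choosing a drift with distinct frequencies, which replaces the square of one linear form by its average, a sum of several squares. Finally, strongly positive curvature requires estimates on more than $2$-planes. These come from a division lemma for quadratic forms modulo $4$-forms (Proposition~\ref{prop:division}), which is uniform near the points where the set of flat planes jumps in dimension.

Section~\ref{sec:strong} contains a dual description of strongly positive curvature and the variation formulas we need. In Section~\ref{sec:products}, we describe the initial metrics and prove the division lemma. The perturbations are defined and computed in Section~\ref{sec:perturb}. In Section~\ref{sec:existence}, we prove the criterion and deduce Theorem~\ref{thm:A}.

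\section{Strongly positive curvature}\label{sec:strong}

In this section, we collect the general facts used in the construction.

\subsection{Modified curvature operators}
We regard a curvature operator $R$ as a quadratic form on $\wedge^2T$, where $T$ is a tangent space, so that $R(\xi\wedge\eta)=\ip{R(\xi,\eta)\eta}{\xi}$. The same letter denotes a quadratic form and its symmetric bilinear form. The quadratic forms that vanish on all decomposable $2$-vectors are exactly those given by $4$-forms~\cite{thorpe}. We write $F\equiv F'$ if $F-F'$ is of this kind.

A \emph{virtual plane} is a finite family $\sigma=(\sigma^1,\dots,\sigma^r)$ in $\wedge^2T$ with $\sum_j\sigma^j\wedge\sigma^j=0$. We view it as an element of $\wedge^2T\otimes\cH$, where $\cH=\R^r$, and put $F(\sigma)=\sum_jF(\sigma^j)$ for any quadratic form $F$. Linear forms on $\wedge^2T$ thus take values in $\cH$, and their products are inner products in $\cH$. If $F\equiv F'$, then $F(\sigma)=F'(\sigma)$. Linear maps $T\to T'$ take virtual planes to virtual planes.

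We identify two virtual planes if they define the same operator $\sum_j\sigma^j\otimes\sigma^j$. With this identification, the unit virtual planes of a closed manifold form a compact space. The following is an instance of semidefinite duality; see \cite{bkm} for this point of view.

\begin{lemma}\label{lem:dual}
There is a $4$-form $\omega$ such that $R+\omega$ is positive-definite if and only if $R(\sigma)>0$ for every virtual plane $\sigma\neq0$.
\end{lemma}

\begin{proof}
Necessity is clear. If the affine space $R+\wedge^4T$ misses the open cone of positive-definite forms, a hyperplane separates them. This gives a positive-semidefinite $\rho\neq0$ that is orthogonal to all $4$-forms and has $\ip R\rho\leq0$. Writing $\rho=\sum_j\sigma^j\otimes\sigma^j$ yields a virtual plane with $R(\sigma)\leq0$.
\end{proof}

For a Riemannian submersion, O'Neill's formula says $R(\sigma)\equiv\overline R(\overline\sigma)+3|A(\overline\sigma)|^2$, where $\overline\sigma$ is the horizontal lift. Hence, as in \cite[Thm.~A]{strongpos},
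\begin{equation}\label{eq:oneill}
R(\sigma)\geq\overline R(\overline\sigma)\quad\text{for every virtual plane }\sigma .
\end{equation}

\subsection{Variations along flats}
Let $h,k$ be symmetric $2$-tensors on a closed manifold $(N,\g)$, also regarded as endomorphisms. Put
\begin{equation}\label{eq:gs}
S_s=\Id-s\,h-s^2k,\qquad \g_s=\g(S_s^{-1}\cdot,\cdot).
\end{equation}
Then $\g_s=\g+sh+s^2(h^2+k)+O(s^3)$, and the covector $\g_s(S_s\xi,\cdot)$ does not depend on $s$. Letting $S_s$ act on $2$-vectors, we expand
\begin{equation}\label{eq:expand}
R_{\g_s}(S_s\sigma)=R_\g(\sigma)+sF_1[h](\sigma)+s^2\big(F_2[h]+F_1[k]\big)(\sigma)+O(s^3).
\end{equation}
Here $F_1[h]$ is linear and $F_2[h]$ is quadratic in $h$. By the first variation formula for the curvature tensor, $F_1[h](\xi\wedge\eta)$ is the sum of
\begin{equation}\label{eq:K}
\cK[h](\xi,\eta)=(\nabla^2_{\xi,\eta}h)(\xi,\eta)-\tfrac12(\nabla^2_{\xi,\xi}h)(\eta,\eta)-\tfrac12(\nabla^2_{\eta,\eta}h)(\xi,\xi)
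\end{equation}
and of constant multiples of the \emph{curvature terms} $h(R(\xi,\eta)\eta,\xi)$ and $h(R(\xi,\eta)\xi,\eta)$.

\begin{lemma}\label{lem:flat}
Let $\Sigma\subset N$ be totally geodesic, and suppose that $R(\xi,\eta)=0$ and $h(\xi,\eta)=0$ for all $\xi,\eta$ tangent to $\Sigma$. For such $\xi,\eta$, put $\vartheta=h\xi\wedge\eta+\xi\wedge h\eta$, and define a normal vector $\Pi(\xi,\eta)$ by
\[
2\ip{\Pi(\xi,\eta)}{\nu}=(\nabla_\xi h)(\eta,\nu)+(\nabla_\eta h)(\xi,\nu)-(\nabla_\nu h)(\xi,\eta),\qquad\nu\perp\Sigma .
\]
Then, for every vector $\nu$,
\begin{equation}\label{eq:grad}
F_1[h](\xi\wedge\eta,\nu\wedge\eta)=\ip{(\nabla_\xi\Pi)(\eta,\eta)-(\nabla_\eta\Pi)(\xi,\eta)}{\nu}-R(\vartheta,\nu\wedge\eta).
\end{equation}
If this vanishes for all $\nu$, and the same holds with $\xi$ and $\eta$ exchanged, then
\begin{equation}\label{eq:second}
F_2[h](\xi\wedge\eta)=\cK[h^2](\xi,\eta)+|\Pi(\xi,\eta)|^2-\ip{\Pi(\xi,\xi)}{\Pi(\eta,\eta)}-R(\vartheta).
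\end{equation}
\end{lemma}

\begin{proof}
Take $k=0$, and let $\dot R$ be the derivative of $R_{\g_s}$ at $s=0$. On $\Sigma$, the metric $\g_s$ induces $\g+s^2h^2+O(s^3)$, with second fundamental form $s\Pi+O(s^2)$. By the Gauss equation, the tangential components of $R_{\g_s}$ are $O(s^2)$, and the coefficient of $s^2$ in $R_{\g_s}(\xi\wedge\eta)$ consists of the first three terms of \eqref{eq:second}. By the Codazzi equation, $\dot R(\xi\wedge\eta,\nu\wedge\eta)$ is the first term of \eqref{eq:grad}.

Now $S_s(\xi\wedge\eta)=\xi\wedge\eta-s\vartheta+O(s^2)$, and $\xi\wedge\eta\in\ker R$. This gives \eqref{eq:grad}, and shows that the remaining part of $F_2[h](\xi\wedge\eta)$ is $R(\vartheta)-2\dot R(\xi\wedge\eta,\vartheta)$. The additional hypothesis, applied with $\nu=h\xi$ and $\nu=h\eta$ respectively, says that $\dot R(\xi\wedge\eta,\vartheta)=R(\vartheta)$.
\end{proof}

\section{Products of spheres}\label{sec:products}

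In this section, we describe the initial metrics and the planes on which their curvature may vanish. Let $n\geq3$, let $M=S^n\times S^n$ carry the product of the unit round metrics, and let $\G=\SO(n+1)$ act diagonally. We identify $\fg$ with $\wedge^2\R^{n+1}$ by $(x\wedge y)z=\ip xzy-\ip yzx$, and give it the usual inner product. Thus $[u,x\wedge y]=ux\wedge y+x\wedge uy$ for $u\in\fg$.

\begin{convention}
For a tangent vector $\xi=(X,Y)$ at $(p,q)\in M$, we write
\[
a=p\wedge X,\qquad b=q\wedge Y,\qquad \mu(\xi)=a+b .
\]
Moreover, $c=\ip pq=\cos d$ with $d\in[0,\pi]$.
\end{convention}

\subsection{Cheeger deformations}
Fix a closed subgroup $\K\subset\G$ and a nonzero $Z\in\fk$. For parameters $\tau>0$, $T\geq2$ and $0\leq\delta\leq1$, define endomorphisms of $\fg$ by
\begin{equation}\label{eq:theta}
\Theta u=\tau\,u_\fk+\ip uZZ,\qquad \Psi=T\Id+\delta\,\Theta .
\end{equation}
Give $\G$ the left-invariant metric $\ip{\Psi^{-1}\cdot}{\cdot}$, and let $\g$ be the product metric on $N=M\times\G$. The diagonal left action of $\G$ on $N$ is free and isometric, with quotient map $(x,\gamma)\mapsto\gamma^{-1}x$ onto $M$. The horizontal vectors at $(x,e)$ are
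\[
\overline\xi=\big(\xi,-\Psi\mu(\xi)\big),\qquad \xi\in T_xM .
\]
We use the map $\xi\mapsto\overline\xi$ to regard $R_\g$, and later all terms of \eqref{eq:expand}, as fields of quadratic forms on $\wedge^2TM$.

Write $\sigma\in\wedge^2T_{(p,q)}M$ as $(\sigma_1,B,\sigma_2)$, where $\sigma_1\in\wedge^2p^\perp$, $B\in p^\perp\otimes q^\perp$ and $\sigma_2\in\wedge^2q^\perp$. In particular, $X\otimes Y$ stands for $(X,0)\wedge(0,Y)$. Let $[\mu,\mu]$ and $[\mu_\fk,\mu_\fk]$ be the linear maps that take $\xi\wedge\eta$ to $[\mu(\xi),\mu(\eta)]$ and $[\mu(\xi)_\fk,\mu(\eta)_\fk]$. Then
\[
[\mu,\mu](\sigma)=\sigma_1+\sigma_2+L(B),\qquad\text{where } L(X\otimes Y)=[a,b].
\]

For $\delta>0$, the map $\G\times\K\times\R\to\G$ given by $(\gamma,\kappa,t)\mapsto\gamma\kappa\exp(tZ)$ is a Riemannian submersion, if the bi-invariant metrics of the factors are scaled by $1/T$, $1/(\delta\tau)$ and $1/\delta$. The horizontal lift of $\Psi u$ at the identity is $(Tu,\delta\tau u_\fk,\delta\ip uZ)$. By \eqref{eq:oneill}, every virtual plane therefore satisfies
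\begin{equation}\label{eq:R0}
R_\g(\sigma)\geq|\sigma_1|^2+|\sigma_2|^2+\tfrac{T^3}4\big|[\mu,\mu](\sigma)\big|^2+\tfrac{(\delta\tau)^3}4\big|[\mu_\fk,\mu_\fk](\sigma)\big|^2 .
\end{equation}

\subsection{Commuting planes}
Let $\cC_\parallel$ be the set of planes $X\otimes Y$ for which $a$ and $b$ span the same $2$-plane in $\R^{n+1}$. Let $\cC_\perp$ be the set for which they span perpendicular $2$-planes, and put $\cC=\cC_\parallel\cup\cC_\perp$. Each plane in $\cC$ is tangent to a product of two great circles, and $[a,b]=0$ along this torus. Define
\[
\Delta(\sigma)=|\sigma_1|^2+|\sigma_2|^2+|L(B)|^2 .
\]
Both $\cC$ and $\Delta$ are invariant under $\G$ and under the involution $(p,q)\mapsto(p,-q)$, which exchanges $d$ and $\pi-d$.

Every point of $M$ lies on a curve $p=e_0$, $q=\cos d\,e_0+\sin d\,e_1$, with $e_0,e_1$ orthonormal. Along this curve, put $a_0=e_0\wedge e_1$, $W=\{e_0,e_1\}^\perp$, $n_1=a_0p$ and $n_2=a_0q$. We identify both $p^\perp=\R n_1\oplus W$ and $q^\perp=\R n_2\oplus W$ with $\R\oplus W$, and write
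\[
B=B_0\,n_1\otimes n_2+B_1\otimes n_2+n_1\otimes B_2+\beta,\qquad B_1,B_2\in W,\quad\beta\in W\otimes W .
\]
The plane $\sigma_0=n_1\otimes n_2$ belongs to $\cC_\parallel$ for all $d$, and it is the only such plane if $0<d<\pi$. At $d=0$, the set $\cC_\parallel$ consists of all planes $X\otimes X$. The planes of $\cC_\perp$ occur at $d=\pi/2$, and are the $X\otimes Y$ with $X,Y\in W$ and $X\perp Y$.

Denote by $B\mapsto B^\wedge$ the map $X\otimes Y\mapsto X\wedge Y$. A direct computation gives
\begin{align}
L(B)&=n_2\wedge B_2-n_1\wedge B_1+\cos d\;\beta^\wedge+\sin d\,(\tr\beta)\,a_0,\label{eq:L}\\
|L(B)|^2&=\cos^2\tfrac d2\,|B_1-B_2|^2+\sin^2\tfrac d2\,|B_1+B_2|^2+\cos^2d\,|\beta^\wedge|^2+\sin^2d\,|\tr\beta|^2.\label{eq:Lnorm}
\end{align}
Among the Pl\"ucker relations are
\begin{equation}\label{eq:plucker}
B_{ij}B_{kl}-B_{il}B_{kj}\equiv(\sigma_1)_{ik}(\sigma_2)_{jl},\qquad
\sigma_1\wedge B_{\bullet\,l}\equiv0,\qquad\sigma_2\wedge B_{k\,\bullet}\equiv0 .
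\end{equation}
A quadratic form in $B$ that vanishes on all $X\otimes Y$ is a combination of $2\times2$ minors, so it is $O(|\sigma_1||\sigma_2|)$ on virtual planes. For instance,
\begin{equation}\label{eq:lagrange}
|\beta|^2=|\beta^\wedge|^2+|\tr\beta|^2+O(|\sigma_1||\sigma_2|).
\end{equation}
For the same reason, a biquadratic form in $(X,Y)$ has a well-defined value on any virtual plane with $\sigma_1=\sigma_2=0$.

Put $m(\sigma)=\sin^2d\,|\beta|^2$, which is continuous over all of $M$. Call a virtual plane \emph{null} if $\Delta(\sigma)=0$. Call a null virtual plane \emph{parallel} if $m(\sigma)=0$, and \emph{perpendicular} if $d=\pi/2$ and $B=\beta$.

\begin{remark}\label{rem:null}
By \eqref{eq:Lnorm} and \eqref{eq:lagrange}, a parallel virtual plane is a multiple of $\sigma_0$ if $0<d<\pi$, and has symmetric $B$ if $d=0$. A perpendicular one has $\tr\beta=0$. Null virtual planes with $d\neq\pi/2$ are parallel. If $d=\pi/2$, then $B_1=B_2=0$, so $B_0\in\cH$ is orthogonal to all entries of $\beta$, by \eqref{eq:plucker}. Hence every null virtual plane splits into a parallel and a perpendicular one, with $F(\sigma)=F(\sigma_\parallel)+F(\sigma_\perp)$ for all $F$, and $m(\sigma)=|\sigma_\perp|^2$.
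\end{remark}

\subsection{A division lemma}
A smooth field $F$ of quadratic forms on $\wedge^2TM$ is \emph{critical} at a plane if the function $(\xi,\eta)\mapsto F(\xi\wedge\eta)$ on $TM\oplus TM$ vanishes, together with its differential, at a basis of that plane. It is \emph{fiberwise critical} if this holds with the base point kept fixed.

\begin{proposition}\label{prop:division}
Let $F$ be a smooth field of quadratic forms that vanishes on $\cC$. There are constants $C=C(n)$ and $C_F$ such that, for every unit virtual plane $\sigma$:
\begin{itemize}
\item[(a)] $|F(\sigma)|\leq C\,\|F\|_{C^1}\,\Delta(\sigma)^{1/2}$;
\item[(b)] if $F$ is critical along $\cC_\parallel$, then $|F(\sigma)|\leq C_F\big(\Delta(\sigma)+\Delta(\sigma)^{1/2}m(\sigma)^{1/2}\big)$;
\item[(c)] if $F$ is critical along $\cC$, then $|F(\sigma)|\leq C_F\,\Delta(\sigma)$.
\end{itemize}
\end{proposition}

\begin{proof}
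We may assume $d\leq\pi/2$, and work in the frames above. Choose $d_0\in\{0,\pi/2\}$ such that $t=|d-d_0|\leq\pi/4$. Let $\cL$ be the space of linear forms in $\sigma$, and let $\cN\subset\cL$ consist of those that vanish on $\sigma_0$. Let $\cA\subset\cN$ be spanned by the components of
\[
\sigma_1,\ \sigma_2,\ B^\wedge\quad\text{if }d_0=0,\qquad\qquad
\sigma_1,\ \sigma_2,\ B_1,\ B_2,\ \tr\beta\quad\text{if }d_0=\pi/2 .
\]
Write $|\cA|$ and $|\cN|$ for the norms of the corresponding components of $\sigma$. By \eqref{eq:Lnorm} and \eqref{eq:lagrange},
\begin{equation}\label{eq:control}
|\cA|+t\,|\cN|\leq C\Delta^{1/2}.
\end{equation}
Products such as $\cA\cN$ will denote linear spans of products, modulo $4$-forms. We claim that a quadratic form $P$ has the following properties, where $\cC$ refers to the planes at $d_0$.
\begin{itemize}
\item[(1)] If $P(\sigma_0)=0$, then $P\in\cN\cL$. If $P$ is fiberwise critical at $\sigma_0$, then $P\in\cN\cN$.
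\item[(2)] If $P$ vanishes on $\cC$, then $P\in\cA\cL$.
\item[(3)] If $P$ vanishes on $\cC$ and is fiberwise critical at $\sigma_0$, then $P\in\cA\cN$.
\item[(4)] If $P$ is fiberwise critical at all planes of $\cC$, then $P\in\cA\cA$.
\end{itemize}

\smallskip\noindent\emph{Proof of (1).}
If $P(\sigma_0)=0$, then $P\in B_0\lambda+\cN\cN$ with $\lambda\in\cN$. Criticality means that $\lambda$ vanishes on the tangent space to the Grassmannian at $\sigma_0$, so that $\lambda$ involves only $\beta$, $\sigma_1|_W$ and $\sigma_2|_W$. By \eqref{eq:plucker},
\begin{equation}\label{eq:B0}
B_0\,\sigma_i|_W\in\cA\cN,\qquad B_0\,\beta\in B_1\otimes B_2+\cA\cA ,
\end{equation}
and (1) follows.

\smallskip\noindent\emph{Proof of (2).}
We argue modulo $\cA\cL$, which contains the $2\times2$ minors of $B$. If $d_0=0$, then $P$ is a quadratic form in the symmetric part of $B$ that vanishes on all $X\otimes X$. Hence it is a combination of $2\times 2$ minors. If $d_0=\pi/2$, then $P$ is a quadratic form in $\beta$, by \eqref{eq:B0} and since $P(\sigma_0)=0$. The polynomial $P(X\otimes Y)$ vanishes on the zero set of $\ip XY$, which is irreducible and changes sign, because $\dim W\geq2$. So $P(X\otimes Y)$ is divisible by $\ip XY$, and $P$ is a multiple of $\tr\beta$ up to minors.

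\smallskip\noindent\emph{Proof of (3).}
By (2), we have $P\in B_0\lambda+\cA\cN$ with $\lambda\in\cA$. As in (1), the form $\lambda$ involves only the $\sigma_i|_W$ and either $\beta^\wedge$ (if $d_0=0$) or $\tr\beta$ (if $d_0=\pi/2$). Now apply \eqref{eq:B0}. In the first case $B_1\wedge B_2=B_1\wedge(B_2-B_1)\in\cA\cN$, and in the second case $\ip{B_1}{B_2}\in\cA\cA$.

\smallskip\noindent\emph{Proof of (4) for $d_0=0$.}
Put $(A_1,A_2,A_3)=(\sigma_1,\sigma_2,B^\wedge)$. By (2), modulo $\cA\cA$ we have $P=\sum_jP_j(A_j,B^{\rm sym})$ with $P_j$ bilinear. At the plane $X\otimes X$, the first variations of the $A_j$ are $X\wedge\nu_j$, where the $\nu_j$ are arbitrary and independent. Hence $P_j(X\wedge\nu,X\otimes X)=0$ for all $X,\nu$.

In other words, $X\mapsto P_j(\cdot,X\otimes X)$ is a $2$-form with quadratic coefficients whose contraction with the radial vector field vanishes. By Cartan's formula, it is the contraction of the radial field with a $3$-form $X\mapsto\alpha_X$ with linear coefficients. Thus, in an orthonormal basis $f_k$,
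\[
P_j(A_j,B^{\rm sym})=\sum_{k,l}B^{\rm sym}_{kl}\,\alpha_{f_l}(f_k\wedge A_j).
\]
Modulo $\cA\cA$, we may replace $B^{\rm sym}$ by $B$ or by its transpose. For $j=1,2$, the result is a $4$-form, by \eqref{eq:plucker}. For $j=3$, it vanishes on all $X\otimes Y$, and so lies in $\cA\cA$.

\smallskip\noindent\emph{Proof of (4) for $d_0=\pi/2$.}
Let $W_1,W_2$ be the copies of $W$ in the two factors, put $U_i=W_i\oplus\R n_1\oplus\R n_2$, and let $A_i$ be the component of $\sigma$ in $W_i\wedge U_i$. It consists of $\sigma_i$ and $B_i$. By (3), modulo $\cA\cA$,
\[
P=P_0(\beta)\tr\beta+P_1(A_1,\beta)+P_2(A_2,\beta).
\]
At $X\otimes Y\in\cC_\perp$, the first variations of $\tr\beta$, $A_1$ and $A_2$ are independent, and range over $\R$, $X\wedge U_1$ and $Y\wedge U_2$. So $P_0$ vanishes on $\cC_\perp$, and is a multiple of the trace.

Likewise, $P_1(X\wedge\nu,X\otimes Y)=0$ whenever $X\perp Y$. This polynomial therefore equals $\ip XY\lambda(X,\nu)$, where $\lambda$ is bilinear and $\lambda(X,X)=0$. After subtracting $\lambda(A_1)\tr\beta\in\cA\cA$, we may assume that it vanishes identically. Then
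\[
P_1(X\wedge\nu,X'\otimes Y)=\alpha_Y(X,\nu,X'),
\]
where $\alpha_Y$ is a $3$-form on $U_1$ that is linear in $Y$ and vanishes on multiples of $n_1\wedge n_2$. Regard $\alpha\in\wedge^3U_1^*\otimes W_2^*$ as a $4$-form. Up to a nonzero constant factor, its quadratic form is $P_1(A_1,\beta)$ plus products of components of $A_1$ and $A_2$. Hence $P_1(A_1,\beta)\in\cA\cA$. The same argument applies to $P_2$.

\smallskip
We now let $d$ vary. For (a), write $F=F^0+tG$, where $F^0$ is the value at $d_0$. By (1) and (2), $F^0\in\cA\cL$ and $G\in\cN\cL$, with coefficients bounded by $C\|F\|_{C^1}$. So (a) follows from \eqref{eq:control}. In case (b) with $d_0=\pi/2$, we even have $F^0\in\cA\cN$ and $G\in\cN\cN$. This gives $|F|\leq C_F\Delta^{1/2}|\cN|$,  which suffices because $|\cN|\leq C(\Delta^{1/2}+m^{1/2})$.

In the remaining cases, $F$ is critical at all planes of $\cC$ at $d_0$. Write $F=F^0+tF^1+t^2G$ by Taylor's formula. Then $F^1$ vanishes on these planes, and both $F^1$ and $G$ are fiberwise critical at $\sigma_0$. Thus $F^0\in\cA\cA$, $F^1\in\cA\cN$ and $G\in\cN\cN$, and \eqref{eq:control} gives $|F|\leq C_F\Delta$. All constants are uniform in the choice of $e_0,e_1$, by compactness.
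\end{proof}

In particular, by (a), two smooth fields of quadratic forms that agree on $\cC$ agree on all null virtual planes.

\section{Perturbed curvature operators}\label{sec:perturb}

In this section, we define the perturbations and compute their effect on $\cC$.

A symmetric $2$-tensor on $M=M\times\{e\}$ has a unique $\G$-invariant extension to $N$ that vanishes whenever one argument is tangent to the factor $\G$. We denote it by the same letter. If $h$ and $k$ are such extensions, then the metric $\g_s$ of \eqref{eq:gs} is $\G$-invariant, and its horizontal vectors at $(x,e)$ are the $S_s\overline\xi$. By Lemma~\ref{lem:dual} and \eqref{eq:oneill}, the quotient metric on $M$ has strongly positive curvature as soon as \eqref{eq:expand} is positive on all unit virtual planes of $M$.

We write $F_1^\delta$ and $F_2^\delta$ to record the dependence on $\delta$, which is smooth. If $\xi\wedge\eta\in\cC$, then $R(\overline\xi,\overline\eta)$ takes values tangent to $\G$, so the curvature terms in $F_1^\delta[h]$ vanish. Thus
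\begin{equation}\label{eq:onC}
F_1^\delta[h](\xi\wedge\eta)=\cK[h](\overline\xi,\overline\eta).
\end{equation}
This depends only on the restriction of $h$ to the totally geodesic submanifold $\Gamma\times\G$, where $\Gamma\subset M$ is the torus tangent to $\xi\wedge\eta$. Since $\cC$ is $\G$-invariant, we conclude:
\begin{equation}\label{eq:vanish}
\text{if $h$ restricts to zero on all planes of $\cC$, then $F^\delta_1[h]$ vanishes on $\cC$.}
\end{equation}

\subsection{Parallel tori}
Let $w,z\in\R^{n+1}$ be orthonormal, and define
\begin{gather*}
h_\parallel(\xi,\xi)=2\ip{[a,b]}{p\wedge w-q\wedge z},\qquad
k_0(\xi,\xi)=4c\,\ip{a\wedge w}{a\wedge z},\\
f(u)=|u\wedge w|^2+|u\wedge z|^2,\quad u\in\fg .
\end{gather*}
The tensor $h_\parallel$ satisfies the hypothesis of \eqref{eq:vanish}. The quadratic form $f$ vanishes exactly on the multiples of $w\wedge z$.

\begin{lemma}\label{lem:parallel}
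The field $F^0_1[h_\parallel]$ is critical along $\cC_\parallel$. On $\cC_\parallel$,
\[
\big(F^0_2[h_\parallel]+F_1^0[k_0]\big)(X\otimes Y)=\tfrac14f(a)\,|Y|^2 .
\]
\end{lemma}

\begin{proof}
Write $h=h_\parallel$, and normalize so that $a=b$ has unit length. Let $P$ be the plane of $a$, and let $p_0\in P$ be a unit vector. We apply Lemma~\ref{lem:flat} to
\[
\Sigma=\big\{(e^{xa}p_0,\,e^{ya}p_0,\,e^{ra}):x,y,r\in\R\big\}.
\]
Here $X=ap$, $Y=aq$ and $c=\cos(y-x)$. The partial derivatives of $c$ are $c_x=\ip Xq$ and $c_y=\ip Yp=-c_x$. The lifts of $(X,0)$ and $(0,Y)$ are $\overline\xi=\partial_x-T\partial_r$ and $\overline\eta=\partial_y-T\partial_r$.

Along $\Sigma$, the vectors $w,z$ in the definition of $h$ are replaced by $e^{ra}w,e^{ra}z$, whose components $w',z'$ in $P^\perp$ are constant. Let $\nu=(\nu_1,\nu_2,\nu_\G)$ be normal to $\Sigma$, so that $\nu_1,\nu_2\in P^\perp$. Then $h(\partial_r,\cdot)=0$, and
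\[
h(\partial_x,\nu)=c_y\ip{\nu_2}{w'},\qquad h(\partial_y,\nu)=c_x\ip{\nu_1}{z'}.
\]
Under parallel transport in the direction $\nu$, the derivatives of $a$ and $b$ are $\nu_1\wedge X$ and $\nu_2\wedge Y$. The derivative of $[a,b]$ is therefore $\nu_1\wedge p-\nu_2\wedge q$. So the only nonzero component of $\nabla_\nu h$ on $T\Sigma$ is
\[
(\nabla_\nu h)(\partial_x,\partial_y)=-\ip{\nu_1}{w'-cz'}-\ip{\nu_2}{z'-cw'}.
\]
Constant vectors in $P^\perp\oplus P^\perp$ are parallel normal fields. Hence $\Pi(\partial_r,\cdot)=0$, and
\[
\Pi(\partial_x,\partial_x)=c\,(0,w'),\qquad\Pi(\partial_y,\partial_y)=c\,(z',0),\qquad
\Pi(\partial_x,\partial_y)=\tfrac12(w',z')-c\,(z',w').
\]
The components of $\vartheta$ in the second exterior powers of the three factors of $N$ are $c_x\,X\wedge z'$, $c_y\,w'\wedge Y$ and $0$. For any $\nu$, the right-hand side of \eqref{eq:grad} is thus
\[
\ip{c_x(z',0)+c_y(z',w')}{\nu}-c_y\ip{w'}{\nu_2}=0 .
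\]
By symmetry, the same holds with $\overline\xi$ and $\overline\eta$ exchanged. So $F_1^0[h]$ is fiberwise critical along $\cC_\parallel$. Over $0<d<\pi$, the set $\cC_\parallel$ is a section of the Grassmann bundle on which $F_1^0[h]$ vanishes, so $F_1^0[h]$ is critical there. This part of $\cC_\parallel$ is dense, which proves the first assertion.

For the second, note that $f(a)=|w'|^2+|z'|^2$. On $\Sigma$ we have $h^2=c_y^2\,(|w'|^2dx^2+|z'|^2dy^2)$ and $k_0=4c\ip{w'}{z'}dx^2$. Therefore
\begin{align*}
|\Pi(\overline\xi,\overline\eta)|^2-\ip{\Pi(\overline\xi,\overline\xi)}{\Pi(\overline\eta,\overline\eta)}&=\big(\tfrac14+c^2\big)f(a)-2c\ip{w'}{z'},\\
\cK[h^2](\overline\xi,\overline\eta)&=(c_y^2-c^2)f(a),\\
-R(\vartheta)&=-c_y^2f(a),\\
\cK[k_0](\overline\xi,\overline\eta)&=2c\ip{w'}{z'} .
\end{align*}
The sum is $\frac14f(a)$, and we conclude by \eqref{eq:second} and \eqref{eq:onC}.
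\end{proof}

\subsection{Perpendicular tori}
Fix a smooth function $0\leq\varphi\leq1$ of $c$ that equals $1$ near $c=0$ and vanishes for $|c|\geq\frac12$. Given a bilinear form $V$ on $\fg$, define
\[
v(\xi,\xi)=2\varphi\,V(p\wedge X_W,\,q\wedge Y_W),\qquad h_\perp=c\,v,
\]
where $X_W,Y_W$ are the components in $W=\{p,q\}^\perp$. Again, $h_\perp$ satisfies the hypothesis of \eqref{eq:vanish}. Let $V(\beta)$ be the linear form in $\beta$ whose value on $X\otimes Y$ is $V(a,b)$.

\begin{lemma}\label{lem:perp}
The field $F_1^0[h_\perp]-\varphi\,V(\beta)\tr\beta$ is critical along $\cC$. Moreover, for all $\varepsilon\in\R$,
\[
F^0_2[h_\perp]=\tfrac12V(a,b)^2\ \text{ on }\cC_\perp,\qquad
F_2^0[h_\perp+\varepsilon h_\parallel]=\varepsilon^2F^0_2[h_\parallel]\ \text{ on }\cC_\parallel .
\]
\end{lemma}

\begin{proof}
Near the flats $\Sigma$ of the previous proof, $h_\perp$ is a sum of products of two $1$-forms that vanish on $T\Sigma$. So it contributes nothing to $\Pi$, to $\vartheta$, or to the restriction of $h^2$ to $\Sigma$. Since $\beta$ vanishes on $\cC_\parallel$ over the support of $\varphi$, Lemma~\ref{lem:flat} gives both assertions about $\cC_\parallel$, as before.

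Now let $X\otimes Y\in\cC_\perp$, and put $\xi=(X,0)$ and $\eta=(0,Y)$. Let $\Sigma$ be the product of the torus $\Gamma$ with $\exp(\R a+\R b)\subset\G$. The function $c$ vanishes on $\Sigma$. The restriction of $v$ to $\Sigma$ is parallel, because $\exp(\R a+\R b)$ fixes $a$ and $b$, and it satisfies
\[
v(\overline\xi,\overline\xi)=v(\overline\eta,\overline\eta)=0,\qquad v(\overline\xi,\overline\eta)=V(a,b).
\]
Expand $F_1^0[c\,v]$ by \eqref{eq:K} and the Leibniz rule, as a function on $TM\oplus TM$. With the exception of $\nabla^2c(\xi,\eta)\,v(\xi,\eta)$, every term is a product of two functions that vanish at our pair $(\xi,\eta)$. This includes the curvature terms. For a nearby pair $\xi=(X,Y')$ and $\eta=(X',Y)$, at a nearby point,
\[
\nabla^2c(\xi,\eta)=\ip XY+\ip{X'}{Y'}-c\ip\xi\eta .
\]
This agrees to first order with $\tr\beta=\ip{X_W}{Y_W}-\ip{X'_W}{Y'_W}$, which proves criticality along $\cC_\perp$.

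Finally, $h_\perp$ vanishes as a tensor at all points of $\Sigma$. So the variation it defines has $S_s=\Id$ along $\Sigma$, and leaves the induced metric unchanged. We have $\Pi=-\frac12v\,\nabla c$ and $|\nabla c|^2=2$, and the Gauss equation gives $F_2^0[h_\perp]=\frac12V(a,b)^2$.
\end{proof}

\subsection{Drift}
For a quadratic form $E$ on $\fg$, let $\ddot E_a(b)$ be the second derivative of $E(b(t))$ at $t=0$, where
\begin{equation}\label{eq:euler}
\dot a=[\Theta a,a],\qquad\dot b=[\Theta a,b],
\end{equation}
with initial values $a$ and $b$. This is biquadratic in $(a,b)$ and depends continuously on $\Theta$. Given $E$, define
\[
k_\parallel(\xi,\xi)=-2f(b),\qquad
k_\perp(\xi,\xi)=-\varphi\,\big(E(p\wedge X_W)+E(q\wedge Y_W)\big).
\]

\begin{lemma}\label{lem:drift}
On $\cC$, we have $F_1^\delta[k_\parallel]=\delta^2\ddot f_a(b)$. The field $F_1^\delta[k_\perp]$ vanishes on $\cC_\parallel$, and equals $\frac12\delta^2\big(\ddot E_a(b)+\ddot E_b(a)\big)$ on $\cC_\perp$.
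\end{lemma}

\begin{proof}
Let $\xi=(X,0)$ and $\eta=(0,Y)$ span a plane of $\cC$. The tensor $k_\parallel$ involves only directions tangent to the second sphere. By \eqref{eq:onC}, $F_1^\delta[k_\parallel](\xi\wedge\eta)=-\frac12(\nabla^2_{\overline\xi,\overline\xi}k_\parallel)(\overline\eta,\overline\eta)$.

Follow the geodesic of $N$ with initial velocity $\overline\xi$, and transport $\overline\eta$ parallel along it. Then $a=p\wedge X$ and $b=q\wedge Y$ stay constant. By conservation of momentum, the $\G$-component $\gamma(t)$ satisfies $\gamma^{-1}\dot\gamma=-\Psi a_t$, where $a_t=\Ad_{\gamma^{-1}}a$. Put also $b_t=\Ad_{\gamma^{-1}}b$. Since $a_t$ and $b_t$ commute,
\[
\dot a_t=[\Psi a_t,a_t]=\delta[\Theta a_t,a_t],\qquad \dot b_t=[\Psi a_t,b_t]=\delta[\Theta a_t,b_t].
\]
Along the geodesic, $k_\parallel(\overline\eta,\overline\eta)=-2f(b_t)$, which gives the first formula.

For a perpendicular torus $\Gamma$, we have $\varphi=1$ and $X,Y\in W$ along $\Gamma$, so the same computation applies to each summand of $k_\perp$. For a parallel torus, $k_\perp$ restricts to zero on $\Gamma\times\G$.
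\end{proof}

\section{Existence of strongly positive metrics}\label{sec:existence}

In this section, we combine the perturbations and prove Theorem~\ref{thm:A}.

\subsection{An algebraic criterion}
Call a virtual plane \emph{$\K$-flat} if it is perpendicular and $[\mu_\fk,\mu_\fk](\sigma)=0$. For a quadratic form $E$ on $\fg$, put
\[
E''(u)=\tfrac{\mathrm d^2}{\mathrm dt^2}\Big|_{t=0}E(\Ad_{\exp tZ}u).
\]

\begin{proposition}\label{prop:criterion}
Let $n\geq3$. Suppose there are a closed subgroup $\K\subset\SO(n+1)$, a nonzero $Z\in\fk$, a bilinear form $V$ and a quadratic form $E$ on $\fg$, such that
\begin{equation}\label{eq:Q}
Q=V(a,b)^2+\ip aZ^2E''(b)+\ip bZ^2E''(a)
\end{equation}
is positive on all nonzero $\K$-flat virtual planes. Then $S^n\times S^n$ admits a metric with strongly positive curvature.
\end{proposition}

\begin{proof}
In \eqref{eq:gs}, take
\[
h=h_\perp+\varepsilon h_\parallel,\qquad k=\varepsilon^2k_0+\delta^{-2}\big(k_\perp+\varepsilon^2\lambda\,k_\parallel\big).
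\]
We choose the positive parameters in the order $\tau$, $\lambda$, $T$, $\varepsilon$, $\delta$, $s$.

\smallskip\noindent\emph{Choice of $\tau$.}
For $\tau=0$, the flow \eqref{eq:euler} preserves $\ip aZ$, and $\ddot E_a(b)=\ip aZ^2E''(b)$. The unit $\K$-flat virtual planes form a compact set. So for small $\tau>0$, there is $\kappa_\perp>0$ such that
\begin{equation}\label{eq:kperp}
\tfrac12\big(V(a,b)^2+\ddot E_a(b)+\ddot E_b(a)\big)\geq\kappa_\perp|\sigma|^2
\end{equation}
on $\K$-flat virtual planes. We also take $\tau$ so small that $\ip{\Theta a}a$ is not constant on the $\G$-orbit of unit decomposable $2$-vectors. This is possible because $\ip aZ^2$ is not constant there. Choose $w,z$ so that $a_*=w\wedge z$ is not a critical point of this function, that is, $[\Theta a_*,a_*]\neq0$.

\smallskip\noindent\emph{Choice of $\lambda$.}
On a parallel virtual plane, the value of $f(a)|Y|^2$ is $\sum_{j,l}f(p\wedge B^j_{\bullet\,l})\geq0$. If it vanishes, all columns of all $B^j$ lie in the space $\{X\in p^\perp:p\wedge X\in\R a_*\}$, whose dimension is at most one. By Remark~\ref{rem:null}, the virtual plane is then a multiple of an ordinary plane with $a=b=a_*$. On such a plane,
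\[
\ddot f_a(b)=2f\big([\Theta a_*,a_*]\big)>0,
\]
since $[\Theta a_*,a_*]$ is nonzero and orthogonal to $a_*$. By compactness, there are $\lambda,\kappa_\parallel>0$ such that, on parallel virtual planes,
\begin{equation}\label{eq:kpar}
\tfrac14f(a)|Y|^2+\lambda\ddot f_a(b)\geq\kappa_\parallel|\sigma|^2 .
\end{equation}

\smallskip\noindent\emph{Terms of order zero and one.}
From now on, $\sigma$ is a unit virtual plane and $\varepsilon,\delta\leq1$. Constants $C$ depend only on the choices made so far, while constants $C_T$ may also depend on $T$. By \eqref{eq:L}, the $a_0$-component of $[\mu,\mu](\sigma)$ is $\sin d\,\tr\beta$. Since $T\geq2$, inequality \eqref{eq:R0} yields
\begin{equation}\label{eq:order0}
R_\g\geq\tfrac14\Delta+\tfrac{T^3}8\sin^2d\,|\tr\beta|^2+\tfrac{(\delta\tau)^3}4\big|[\mu_\fk,\mu_\fk]\big|^2 .
\end{equation}

By \eqref{eq:vanish}, the field $F_1^\delta[h]-F_1^0[h]$ vanishes on $\cC$, and its $C^1$-norm is at most $C_T\delta$. Apply part (a) of Proposition~\ref{prop:division} to it, part (b) to $F^0_1[h_\parallel]$, and part (c) to the field in Lemma~\ref{lem:perp}. We obtain
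\[
|F_1^\delta[h]|\leq C\,m^{1/2}\sin d\,|\tr\beta|+C_T\big(\varepsilon m^{1/2}+\delta\big)\Delta^{1/2}+C_T\Delta .
\]
Completing squares against \eqref{eq:order0} shows that, for small $s>0$,
\begin{equation}\label{eq:order1}
R_\g+sF_1^\delta[h]\geq\Lambda-s^2\Upsilon,
\end{equation}
where
\[
\Lambda=\tfrac18\Delta+\tfrac{(\delta\tau)^3}4\big|[\mu_\fk,\mu_\fk]\big|^2,\qquad
\Upsilon=\big(CT^{-3}+C_T\varepsilon^2\big)m+C_T\delta^2 .
\]

\smallskip\noindent\emph{Term of order two.}
Suppose that $\Lambda(\sigma)=0$, and split $\sigma$ as in Remark~\ref{rem:null}. Since $[\mu_\fk,\mu_\fk](\sigma_0)=0$, the part $\sigma_\perp$ is $\K$-flat. Up to an error $C_T\delta$, we may replace $F_2^\delta[h]$ and $F_1^\delta[k_0]$ by their values at $\delta=0$. The formulas of Lemmas~\ref{lem:parallel}, \ref{lem:perp} and \ref{lem:drift} extend from $\cC$ to null virtual planes, by Proposition~\ref{prop:division}(a). Together with \eqref{eq:kperp} and \eqref{eq:kpar}, they give
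\[
\big(F_2^\delta[h]+F_1^\delta[k]\big)(\sigma)\geq\varepsilon^2\kappa_\parallel|\sigma_\parallel|^2+(\kappa_\perp-C_T\varepsilon)|\sigma_\perp|^2-C_T\delta .
\]
Recall that $m(\sigma)=|\sigma_\perp|^2=1-|\sigma_\parallel|^2$, and that $\kappa_\perp$ does not depend on $T$. We can therefore choose $T$ large, then $\varepsilon$ small, and then $\delta$ small, so that the continuous function
\[
\Xi=F_2^\delta[h]+F_1^\delta[k]-\Upsilon
\]
is positive on all unit virtual planes with $\Lambda=0$.

\smallskip
With these parameters fixed, \eqref{eq:expand} and \eqref{eq:order1} give
\[
R_{\g_s}(S_s\overline\sigma)\geq\Lambda(\sigma)+s^2\,\Xi(\sigma)-O(s^3),
\]
uniformly on the compact space of unit virtual planes. The function $\Xi$ has a positive lower bound on a neighborhood of $\{\Lambda=0\}$, and $\Lambda\geq0$ has one on its complement. So the right-hand side is positive for all small $s>0$, and the quotient of $\g_s$ has strongly positive curvature.
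\end{proof}

\subsection{The products $S^3\times S^3$ and $S^7\times S^7$}
For $n=3,5,7$, let $\K$ be as in \eqref{eq:pairs}, and write $\fg=\fk\oplus\fp$. These are symmetric pairs; for $n=7$, this follows from triality~\cite{harvey}. Let $\mu_\fp$ be the $\fp$-component of $\mu$.

\begin{lemma}\label{lem:rankone}
If $\sigma$ is $\K$-flat, then its image in $\wedge^2\fp$ under $\mu_\fp$ is zero.
\end{lemma}

\begin{proof}
The $\fk$-component of $[\mu,\mu]$ is $[\mu_\fk,\mu_\fk]+[\mu_\fp,\mu_\fp]$, so $[\mu_\fp,\mu_\fp](\sigma)=0$. The curvature operator of $\G/\K$ is the squared norm of the bracket $\wedge^2\fp\to\fk$. It therefore vanishes on the image of $\sigma$, which is a virtual plane. But $S^2$, $\C P^3$ and $\R P^7$ have strongly positive curvature, by \eqref{eq:oneill} applied to round spheres. Now use Lemma~\ref{lem:dual}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A} for $n=3,7$]
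Take any nonzero $Z\in\fk$, let $E=0$, and let $V(a,b)=\Phi(a\wedge b)$, where $\Phi$ is the volume form of $\R^4$ or the Cayley form of $\R^8$. By Proposition~\ref{prop:criterion}, it suffices to show that $|V(\beta)|^2=|\beta|^2$ on $\K$-flat virtual planes.

If $n=3$, then $\dim W=2$ and $|V(\beta)|=|\beta^\wedge|$, so this follows from \eqref{eq:lagrange}.

If $n=7$, choose the sign of $\Phi$ so that, as an operator on $\wedge^2\R^8$, it has the eigenvalue $3$ on $\fp$ and $-1$ on $\fk$; see~\cite{bryant}. Then $4\ip{u_\fp}{u'_\fp}=\ip u{u'}+\Phi(u\wedge u')$. For $p\perp q$ and $X,Y\in W$, we get
\[
16\,|a_\fp\wedge b_\fp|^2=|X|^2|Y|^2-V(a,b)^2 .
\]
This biquadratic identity extends to perpendicular virtual planes, and its left-hand side vanishes on the $\K$-flat ones, by Lemma~\ref{lem:rankone}.
\end{proof}

\subsection{The product $S^5\times S^5$}
Identify $\R^6$ with $\C^3$. Let $J$ be the complex structure and $\omega$ the K\"ahler form, and put $\Phi=\frac12\omega\wedge\omega$. As before, $\Phi(\beta)$ is the linear extension of $\Phi(a\wedge b)$. In this case, $\Phi$ vanishes on some $\K$-flat planes, namely those for which one of $a,b$ is a complex line and the other is isotropic for $\omega$.

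\begin{lemma}\label{lem:five}
Every $\K$-flat virtual plane is a union of families of the following two kinds:
\begin{itemize}
\item[(i)] a perpendicular virtual plane with $|\Phi(\beta)|^2=|\beta|^2$;
\item[(ii)] a multiple of a plane in $\cC_\perp$ for which $a$ or $b$ spans a complex line.
\end{itemize}
\end{lemma}

\begin{proof}
The natural map $\wedge^2_\R\C^3\to\wedge^2_\C\C^3$ has kernel $\fk=\mathfrak u(3)$. So, by Lemma~\ref{lem:rankone}, $\beta$ is annihilated by
\begin{equation}\label{eq:five}
X\otimes Y\longmapsto(p\wedge_\C X)\wedge_\R(q\wedge_\C Y).
\end{equation}
If $q=\pm Jp$, then $W$ is complex, and $\beta$ is annihilated by $X\otimes Y\mapsto X\wedge JY$. Since $|X\wedge JY|^2=|X|^2|Y|^2-\Phi(a\wedge b)^2$, we are in case (i).

Otherwise, $W=W'\oplus W''$, where $W'=W\cap(\C p+\C q)$ and $W''=(\C p+\C q)^\perp$ both have real dimension $2$. A perpendicular virtual plane with $\beta$ in $W'\otimes W'$ is of kind (i), as in the case $n=3$, because $\Phi$ is the volume form of $\C p+\C q$. Decomposing \eqref{eq:five} according to
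\[
\wedge^2_\C\C^3=\C\,(p\wedge_\C q)\oplus(p\wedge_\C W'')\oplus(q\wedge_\C W'')
\]
shows that $\beta$ has components only in
\[
(W'\otimes W')\oplus\big((W'\cap\C p)\otimes W''\big)\oplus\big(W''\otimes(W'\cap\C q)\big).
\]
If $\omega(p,q)\neq0$, the last two summands are zero, and we are done.

If $\omega(p,q)=0$, take an orthonormal basis of $W$ whose first two vectors are $Jp$ and $Jq$. Then $\beta_{2k}=\beta_{k1}=\beta_{kl}=0$ for $k,l\in\{3,4\}$, and $\beta_{11}=-\beta_{22}$. By \eqref{eq:plucker}, the following inner products in $\cH$ vanish, for $i\in\{1,2\}$:
\[
\beta_{1k}\beta_{2i}=\beta_{1i}\beta_{2k}=0,\qquad
\beta_{k2}\beta_{i1}=\beta_{k1}\beta_{i2}=0,\qquad
\beta_{1k}\beta_{l2}=\beta_{12}\beta_{lk}=0 .
\]
Thus $\cH_1=\operatorname{span}\{\beta_{13},\beta_{14}\}$ and $\cH_2=\operatorname{span}\{\beta_{32},\beta_{42}\}$ are orthogonal to each other and to $\beta_{11},\beta_{21},\beta_{22}$. Choose an orthonormal basis of $\cH$ adapted to them. The members of the family that come from $\cH_1$ lie in $Jp\otimes(Jp)^\perp$, and those from $\cH_2$ lie in $(Jq)^\perp\otimes Jq$. These are of kind (ii). They are decomposable, so the remaining members still form a virtual plane, and it lies in $W'\otimes W'$.
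\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A} for $n=5$]
Let $Z=\operatorname{diag}(i\zeta_1,i\zeta_2,i\zeta_3)\in\mathfrak u(3)$, where the $\zeta_j$ are positive and distinct. For $j<k$, let $\phi_{jk}=dz_j\wedge dz_k$, viewed as a complex-valued linear form on $\fg$. For $r>0$, define
\[
\ell(u)=\ip uZ+r\operatorname{Re}\sum_{j<k}\phi_{jk}(u),\qquad
H(u)=\ip uZ^2+\frac{r^2}2\sum_{j<k}|\phi_{jk}(u)|^2 .
\]
Under $\Ad_{\exp tZ}$, the forms $\phi_{jk}$ rotate with the distinct positive frequencies $\zeta_j+\zeta_k$. Hence $H$ is the mean of $\ell^2$ along this flow. The generator of the flow is skew-symmetric on the space of quadratic forms, so its square is invertible on the forms with mean zero. We can therefore choose $E$ with $E''=H-\ell^2$. Finally, put
\[
V(a,b)=\Phi(a\wedge b)-\omega(a)\omega(b)+\ell(a)\ell(b).
\]
We check that the form $Q$ in \eqref{eq:Q} is positive on both kinds of virtual planes in Lemma~\ref{lem:five}.

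As $\zeta_j\to1$ and $r\to0$, we have $\ell\to\omega$ and $E''\to0$, so $Q$ converges to $\Phi(a\wedge b)^2$. Fix the $\zeta_j$ and $r$ so close to these limits that $Q\geq\frac12|\beta|^2$ on all virtual planes of kind (i).

Now consider a plane of kind (ii), and suppose that $a$ spans a complex line; the other case is symmetric. Since $b$ lies in the orthogonal complement of this line, $\Phi(a\wedge b)=\omega(a)\omega(b)$. Moreover, all $\phi_{jk}(a)$ vanish, so $\ell(a)=\ip aZ$ and $E''(a)=0$. It follows that
\[
Q=\ip aZ^2\big(\ell(b)^2+E''(b)\big)=\ip aZ^2H(b).
\]
Because the $\zeta_j$ are positive, $\ip\cdot Z$ does not vanish on any complex line. So $\ip aZ\neq0$. Also $H(b)>0$, since either $b$ spans a complex line or some $\phi_{jk}(b)$ is nonzero. Hence $Q>0$, and Proposition~\ref{prop:criterion} applies.
\end{proof}

This completes the proof of Theorem~\ref{thm:A}, and with it that of Theorem~\ref{thm:B}.

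\end{document}
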